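\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Long Range Order in Vector Spin Chains:\\
Dyson's Condition without Reflection Positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dyson conjectured that a Heisenberg chain with non-increasing ferromagnetic
couplings $J(n)$ is ordered at low temperature if
$\sum_n (n^3J(n))^{-1}<\infty$. We prove this for classical spins with any
number $N\ge2$ of components. The conclusion survives an arbitrary increase of
the couplings, and for regularly behaved $J$ the condition is also necessary.
For $N\geq3$ the conjecture was known for reflection positive couplings. In
place of Ginibre's inequality, which is not available for these $N$, we use a
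series law: in every $O(N)$ ferromagnet the mean square deviation of the spins
along a path is at most a constant times $N$ times the resistance of the path.
\end{abstract}

\section{Introduction}

In \cite{Dyson} Dyson showed that an Ising chain with non-increasing summable
couplings $J(n)$ has a phase transition if
$\sum_n \log\log(n+4)/(n^3J(n))$ converges. His proof compares the chain with
a hierarchical model by means of Griffiths' inequalities. His discussion of
Heisenberg spins in the same paper led to the conjecture that the Heisenberg
chain is ordered at low temperature whenever $\sum_n1/(n^3J(n))<\infty$. Our
aim is to prove this conjecture for classical spins.

\begin{Definition}
Let $N\ge2$, let $V$ be a finite set and let $K_{uv}=K_{vu}\ge0$ for distinct
$u,v\in V$. The \emph{ferromagnet} with couplings $K$ is the probability
measure on $(\mathbb S^{N-1})^V$ whose density with respect to the uniform
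measure is proportional to
\[
\exp\Big(\sum_{\{u,v\}}K_{uv}\,\sigma_u\cdot\sigma_v\Big).
\]
Its expectation is written $\av{\,\cdot\,}$. For $N=2$ we speak of a
\emph{plane rotator}.
\end{Definition}

The proof works in every dimension. On $\mathbb Z^d$ we use the maximum norm,
and for a positive function $J$ on $\{1,2,\dots\}$ we put
\[
D(J)=\sum_{n=1}^\infty\frac1{n^{2d+1}J(n)} .
\]
Dyson's conjecture is the case $d=1$, $N=3$ of the following result.

\begin{Theorem}\label{main}
Let $J$ be positive and non-increasing and let $\beta>0$. Consider a
ferromagnet on a finite set which contains a cube $Q\subset\mathbb Z^d$, and
suppose that $K_{xy}\ge\beta J(|x-y|)$ for all distinct $x,y\in Q$. Then
\[
\av{\sigma_x\cdot\sigma_y}\ \ge\ 1-\frac{C\,N\,D(J)}{\beta}
\qquad\text{for all }x,y\in Q,
\]
where $C$ depends only on $d$.
\end{Theorem}

For plane rotators Dyson's comparison can be carried out, since Ginibre's
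inequality \cite{Ginibre} makes the correlations increasing in the couplings.
This is the route of Kunz and Pfister \cite{KP}. For $N\ge3$ Ginibre's general
inequality fails \cite{Sylvester}, and we know of no proof that
$\av{\sigma_x\cdot\sigma_y}$ increases with the couplings. Fr\"ohlich, Israel,
Lieb and Simon \cite{FILS} obtained long range order for all $N$ when $J$ is
reflection positive. On the line this essentially means that $J$ is a mixture
of geometric sequences. The property is unstable: it excludes, for instance,
every $J$ that is constant on dyadic intervals. The other approaches to
continuous symmetry breaking that we know concern short range models in
dimension at least three \cite{Balaban,Han}, models with a special quenched
disorder \cite{GS}, or plane rotators \cite{DM}. To our knowledge the
conjecture has remained open for $N\geq3$ outside the reflection positive
class.

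In section 2 we prove a series law for paths in an arbitrary ferromagnet. In
section 3 we combine it with a hierarchy of auxiliary spins to obtain Theorem
\ref{main}. There we also show that for chains with regularly behaved
couplings Dyson's condition is exactly the condition for spontaneous
magnetization. Two auxiliary estimates are collected in the Appendix.

\section{Alignment along a path}

If monotonicity in the couplings were known, one could bound a correlation
from below by deleting all bonds outside a path. The next theorem gives the
resulting estimate up to a constant, together with a maximal version.

\begin{Theorem}\label{series}
Let $v_0,\dots,v_n$ be distinct sites of an arbitrary ferromagnet, let
$\kappa_j=K_{v_{j-1}v_j}>0$ and $r=\sum_{j=1}^n1/\kappa_j$. Then
\[
\Big\langle\max_{j\le n}|\sigma_{v_j}-\sigma_{v_0}|^2\Big\rangle\le10^5Nr .
\]
\end{Theorem}

We use the familiar fact that a ferromagnet becomes a plane rotator with
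random couplings when $N-2$ components are frozen (see e.g.\ \cite{AGS}). These
couplings can be arbitrarily small. We avoid this difficulty by working in
$N-1$ planes at once and stopping the path when it first leaves a spherical
cap.

\begin{proof}
By rotation invariance we may condition on $\sigma_{v_0}=e_1$. For
$i\in\{2,\dots,N\}$ write
\[
(\sigma^1_v,\sigma^i_v)=\rho^i_v(\cos\varphi^i_v,\sin\varphi^i_v),
\qquad \rho_v^i\ge0,\quad\varphi^i_v\in(-\pi,\pi].
\]
Let $\mathcal F_i$ be generated by all components of all spins other than the
first and the $i$-th. The radii $\rho^i_v$ are $\mathcal F_i$-measurable.
Given $\mathcal F_i$, the angles $\varphi_v^i$ have the law of the angles
relative to $v_0$ in the plane rotator with couplings
$K_{uv}\rho^i_u\rho^i_v$.

1. We first treat a single bond $\{v_0,v\}$ with coupling $\kappa$. As
$\rho^i_{v_0}=1$, Lemma \ref{rotator}(b) in the Appendix gives
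\[
\av{\rho^i_v-\sigma^1_v}=\av{\rho^i_v(1-\cos\varphi^i_v)}\le4/\kappa .
\]
For each real $a$ the function $s\mapsto\sqrt{a^2+s}-a$ is concave and
nonnegative on $[0,\infty)$, hence subadditive. Taking $a=\sigma_v^1$ we get
$1-\sigma^1_v\le\sum_{i\ge2}(\rho^i_v-\sigma^1_v)$. Thus every bond $\{u,v\}$
of every ferromagnet satisfies $\av{|\sigma_u-\sigma_v|^2}\le8N/K_{uv}$. By
Markov's inequality the event
\[
B=\{|\sigma_{v_j}-\sigma_{v_{j-1}}|>1/4\text{ for some }j\}
\]
has probability at most $128Nr$.

2. Let $\tau_i$ be the largest $j\le n$ such that
$\rho^i_{v_0},\dots,\rho^i_{v_j}$ are all at least $1/2$, and put
\[
\Theta_i=\max_{j\le\tau_i}|\varphi^i_{v_j}| .
\]
The index $\tau_i$ is $\mathcal F_i$-measurable, and the first $\tau_i$ bonds
of the path have conditional couplings at least $\kappa_j/4$. Lemma
\ref{rotator}(c), applied conditionally on $\mathcal F_i$, yields
$\av{\Theta_i^2}\le2000r$.

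3. Suppose that $B$ does not occur. Let $T$ be the first $j$ with
$|\sigma_{v_j}-e_1|>1/2$, and $T=n$ if there is none. For $j\le T$ we have
$|\sigma_{v_j}-e_1|\le3/4$ and hence $\sigma^1_{v_j}>1/2$. So $T\le\tau_i$ for
every $i$, and for $j\le T$
\[
|\sigma_{v_j}-e_1|^2=2(1-\sigma^1_{v_j})
\le2\sum_{i\ge2}(\sigma^i_{v_j})^2\le2\sum_{i\ge2}\Theta_i^2 .
\]
If the path never leaves the cap $\{|\sigma-e_1|\le1/2\}$, this bounds the
whole maximum. If it does leave, then $2\sum\Theta_i^2>1/4$, while the maximum
is at most $4$. In all cases
\[
\max_{j\le n}|\sigma_{v_j}-e_1|^2\le32\sum_{i\ge2}\Theta_i^2+4\cdot\mathbf 1_B .
\]
The expectation of the right-hand side is at most $(64000+512)Nr$.
\end{proof}

\section{Order in long range models}

\subsection{Results}

In infinite volume Theorem \ref{main} has the following consequence.

\begin{Theorem}\label{infinite}
Let $N\ge2$.

(a) Let $J$ be positive and non-increasing with $D(J)<\infty$. Let
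$J_{xy}=J_{yx}\ge J(|x-y|)$ be couplings on $\mathbb Z^d$ with
$\sum_yJ_{xy}<\infty$ for every $x$. At each inverse temperature $\beta$ there
is a Gibbs state in which $\av{\sigma_x\cdot e_1}\ge1-CND(J)/\beta$ for all
$x$. In particular the rotation symmetry is broken for $\beta>CND(J)$.

(b) Let $d=1$, and let $J$ be positive and satisfy, for some
$c,\varepsilon>0$,
\begin{equation}\label{reg}
c\,(n/m)^{3-\varepsilon}\le\frac{J(m)}{J(n)}\le c^{-1}(n/m)^{1+\varepsilon}
\qquad(m\ge n).
\end{equation}
The chain with couplings $J(|x-y|)$ has a Gibbs state with nonzero
magnetization at some positive temperature if and only if
$\sum_n1/(n^3J(n))<\infty$.
\end{Theorem}

For example, if $J(n)$ lies between two positive multiples of
$n^{-2}(\log(n+1))^a$, then the Heisenberg chain orders exactly when $a>1$.

\medskip
\noindent\textbf{Remark.} The necessity in (b) is the Mermin--Wagner theorem
and is not new. If (\ref{reg}) fails, or if $d\ge2$, the random walk with
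steps proportional to $J$ can be transient although $D(J)=\infty$. We make no
assertion about those couplings, nor about quantum spins.

\medskip
The statement which we prove by induction refers to a decomposition of the
couplings into layers. Fix positive numbers $a_0,a_1,\dots$ and put
\begin{equation}\label{layers}
R=\sum_{j\ge0}\frac{256^{-dj}}{a_j},\qquad\text{assuming}\quad
a_{j+1}\le128^{-d}a_j\quad(j\ge0).
\end{equation}
Call a ferromagnet \emph{$n$-strong} on a cube $I$, contained in its set of
sites, if
\[
K_{xy}\ge\sum_{j=0}^na_j\mathbf 1_{\{|x-y|\le16^j\}}
\qquad\text{for all distinct }x,y\in I .
\]
Nothing is required of the other couplings except that they are nonnegative.

\begin{Proposition}\label{prop}
There is a constant $A=A(d)$ with the following property. Suppose that
$ANR\le1/512$. If a ferromagnet is $n$-strong on a cube $I$ of diameter at
most $16^n$, then $\av{|\sigma_x-\sigma_y|^2}\le ANR$ for all $x,y\in I$.
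\end{Proposition}

\subsection{The main idea of the proof}

As in Dyson's hierarchical model, consider nested cubes
$I_1\subset I_2\subset\cdots$ around a site $x$. The $j$-th layer couples the
spins in $I_j$ with total strength $b_j=a_j|I_j|^2$. One therefore expects the
mean spins of consecutive cubes to form an angle of order $b_j^{-1/2}$. The
triangle inequality would require $\sum b_j^{-1/2}<\infty$, whereas we only
know that $\sum1/b_j<\infty$. The squares of the angles have to be added, and
Theorem \ref{series} does this for single spins along a path.

To produce such a path we add one Gaussian vector for each cube. The enlarged
system is again a ferromagnet once the lengths of the new vectors are fixed.
In it the new vectors form a path whose couplings are of order $b_j$, provided
that the vectors are not too short.

Their lengths are controlled by the induction hypothesis. Since that
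hypothesis concerns \emph{all} ferromagnets with sufficiently large couplings,
it still applies after the $j$-th layer has been removed from $I_j$. Putting
the layer back turns a crude bound on the expected disorder in $I_j$ into an
exponential tail bound. Only a crude bound is needed here, so the constants do
not deteriorate from one scale to the next.

\subsection{Choice of the parameters}

We first deduce Theorem \ref{main} from the Proposition. We may assume
$D(J)<\infty$. Put
\[
a_j=\frac\beta2\,\min_{0\le i\le j}128^{-d(j-i)}J(16^i).
\]
Then $a_{j+1}\le128^{-d}a_j$. For distinct $x,y\in Q$ let $k$ be the least
integer $k\geq0$ with $|x-y|\le16^k$. We have
\[
\sum_{j\ge k}a_j\le2a_k\le\beta J(16^k)\le\beta J(|x-y|)\le K_{xy},
\]
so the ferromagnet is $n$-strong on $Q$ for every $n$. Moreover
\[
R\le\frac2\beta\sum_{j\ge0}\sum_{i\le j}2^{-d(j-i)}\frac{256^{-di}}{J(16^i)}
\le\frac4\beta\sum_{i\ge0}\frac{256^{-di}}{J(16^i)}
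\le\frac{2^{2d+3}}\beta D(J).
\]
The last step compares the $i$-th term with the terms $16^i\le n<2\cdot16^i$
of $D(J)$ and uses the monotonicity of $J$.

If $ANR\le1/512$, the Proposition gives $\av{|\sigma_x-\sigma_y|^2}\le ANR$.
Otherwise $|\sigma_x-\sigma_y|^2\le4\le2048ANR$. Since
$|\sigma_x-\sigma_y|^2=2-2\sigma_x\cdot\sigma_y$, Theorem \ref{main} follows.

\subsection{The hierarchical construction}

We prove the Proposition by induction on $n$. The constant $A\ge10^5$ will be
fixed in section \ref{end}, independently of $n$. For $n=0$ any two distinct
sites of $I$ have a coupling of at least $a_0\geq 1/R$, and Theorem
\ref{series} applies to this bond.

Now let $n\ge1$, and assume the assertion for all smaller indices and all
ferromagnets. We may suppose that the diameter of $I$ exceeds $16^{n-1}$. Fix
$x\in I$ and choose cubes
\[
x\in I_1\subset I_2\subset\dots\subset I_n=I
\]
such that $I_j$ has $16^j$ sites on each side for $j<n$. For $1\le j\le n$ put
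\[
\ell_j=|I_j|,\qquad s_j=a_j\ell_j,\qquad b_j=a_j\ell_j^2,\qquad
m_j=\frac1{\ell_j}\sum_{u\in I_j}\sigma_u .
\]
We have $\ell_1\le17^d$, $\ell_{j+1}\le17^d\ell_j$ and
$\ell_j\ge16^{d(j-1)}$. By (\ref{layers}) it follows that
$s_{j+1}\le\frac{17}{128}s_j$, and that
\begin{equation}\label{sums}
\sum_{i=j+1}^ns_i\le\frac{s_j}6,\qquad
\sum_{i=j}^na_i\le2a_j,\qquad
r:=\sum_{j=1}^n\frac1{b_j}\le256^dR .
\end{equation}

Let $g_1,\dots,g_n$ be standard Gaussian vectors in $\mathbb R^N$, independent
of each other and of the spins. We write $P$ and $\mathbb E$ for the joint
law. Define
\[
\xi_j=s_jm_j+\sqrt{a_j}\,g_j,\qquad \psi_j=\xi_j+\xi_{j+1}+\dots+\xi_n .
\]
Given the spins, the density of $\xi_j$ is proportional to
\[
\exp\Big(-\frac{|\xi_j|^2}{2a_j}+\xi_j\cdot\sum_{u\in I_j}\sigma_u
-a_j\sum_{\{u,v\}\subset I_j}\sigma_u\cdot\sigma_v\Big),
\]
with a normalizing factor that does not depend on the spins. Put
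\[
K'_{uv}=K_{uv}-\sum_{j=1}^na_j\mathbf 1_{\{u,v\in I_j\}} .
\]
These couplings are nonnegative, because $I_j$ has diameter at most $16^j$ and
the ferromagnet is $n$-strong on $I$. Substitute $\xi_j=\psi_j-\psi_{j+1}$,
with $\psi_{n+1}=0$, and let $I_0=\emptyset$. The joint density of
$(\sigma,\psi)$ is then a function of $|\psi_1|,\dots,|\psi_n|$ multiplied by
\[
\exp\Big(\sum_{\{u,v\}}K'_{uv}\,\sigma_u\cdot\sigma_v
+\sum_{j=1}^n\ \sum_{u\in I_j\setminus I_{j-1}}\psi_j\cdot\sigma_u
+\sum_{j=1}^{n-1}\frac{\psi_j\cdot\psi_{j+1}}{a_j}\Big).
\]
Hence, given all the lengths $|\psi_j|$, the spins together with the
directions $\hat\psi_j=\psi_j/|\psi_j|$ form a ferromagnet. It contains the
path $\sigma_x,\hat\psi_1,\dots,\hat\psi_n$, whose successive couplings are
\begin{equation}\label{path}
|\psi_1|,\quad\frac{|\psi_1||\psi_2|}{a_1},\quad\dots,\quad
\frac{|\psi_{n-1}||\psi_n|}{a_{n-1}} .
\end{equation}

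\subsection{Length of the auxiliary spins}

\begin{Lemma}\label{length}
For $1\le j\le n$ we have
\[
P(|m_j|\le3/4)\le\frac{11}{b_j},\qquad
P(|\psi_j|<s_j/3)\le\frac{43N}{b_j}.
\]
\end{Lemma}

\begin{proof}
Let $\av{\,\cdot\,}^{(j)}$ refer to the ferromagnet obtained from the original
one by subtracting $a_j$ from every coupling inside $I_j$. It is
$(j-1)$-strong on $I_j$. Any two sites $u,v\in I_j$ can be joined in at most
$16$ steps, each of which lies in a subcube of $I_j$ of diameter at most
$16^{j-1}$. The induction hypothesis and the triangle inequality in $L^2$ give
\[
\av{|\sigma_u-\sigma_v|^2}^{(j)}\le256ANR\le\frac12 .
\]
Therefore the variable
\[
Y=1-|m_j|^2=\frac1{2\ell_j^2}\sum_{u,v\in I_j}|\sigma_u-\sigma_v|^2
\]
satisfies $\av{Y}^{(j)}\le1/4$.

The density of the original ferromagnet with respect to the weakened one is
proportional to $e^{-b_jY/2}$. By Jensen's inequality
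\[
\av{e^{b_jY/2}}=\frac1{\av{e^{-b_jY/2}}^{(j)}}\le e^{b_j/8}.
\]
Since $|m_j|\le3/4$ means $Y\ge7/16$, this event has probability at most
$e^{-3b_j/32}\le11/b_j$.

For the second estimate let $G_j=\sum_{i\ge j}\sqrt{a_i}\,g_i$. From
(\ref{sums}) we get
\[
|\psi_j|\ge s_j|m_j|-\frac{s_j}6-|G_j|,\qquad \mathbb E|G_j|^2\le2Na_j .
\]
If $|m_j|>3/4$ and $|G_j|\le s_j/4$, then $|\psi_j|\ge s_j/3$. Finally
$P(|G_j|>s_j/4)\le32Na_j/s_j^2=32N/b_j$.
\end{proof}

\subsection{Alignment of $\sigma_x$ with the mean spin}\label{end}

The event $H=\{|\psi_j|\ge s_j/3\text{ for all }j\}$ depends only on the
lengths of the $\psi_j$. By Lemma \ref{length} its complement has probability
at most $43Nr$. On $H$ the couplings (\ref{path}) satisfy
\[
|\psi_1|\ge\frac{b_1}{3\ell_1}\ge\frac{b_1}{9\cdot17^d},\qquad
\frac{|\psi_j||\psi_{j+1}|}{a_j}\ge\frac{\ell_j\,b_{j+1}}{9\,\ell_{j+1}}
\ge\frac{b_{j+1}}{9\cdot17^d}.
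\]
Applying Theorem \ref{series} conditionally on the lengths, we obtain
\begin{equation}\label{first}
\mathbb E|\sigma_x-\hat\psi_n|^2\le(9\cdot17^d\cdot10^5+172)\,Nr .
\end{equation}

The enlarged system depends on $x$, so we replace $\hat\psi_n$ by a direction
which does not. Let $\hat m=m_n/|m_n|$ be the direction of the mean spin of
$I$, with $\hat m=e_1$ if $m_n=0$. We have $\psi_n/s_n=m_n+g_n/\sqrt{b_n}$.
For nonzero vectors $p,q$ the distance between $p/|p|$ and $q/|q|$ is at most
$2|p-q|/|q|$. Distinguishing whether $|m_n|>3/4$ or not, and using Lemma
\ref{length}, we find
\begin{equation}\label{second}
\mathbb E|\hat\psi_n-\hat m|^2\le\frac{64N}{9b_n}+\frac{44}{b_n}\le52Nr .
\end{equation}

Together, (\ref{sums}), (\ref{first}) and (\ref{second}) give
\[
\av{|\sigma_x-\hat m|^2}\le C_0NR\qquad\text{for every }x\in I .
\]
The constant $C_0$ depends only on $d$. In particular it depends neither on
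$n$ nor on $A$, which has entered only through the assumption $ANR\le1/512$.
Hence $\av{|\sigma_x-\sigma_y|^2}\le4C_0NR$ for $x,y\in I$. With
$A=\max(10^5,4C_0)$ the induction is complete. This proves Proposition
\ref{prop} and Theorem \ref{main}.

\subsection{Passage to infinite volume}

\textbf{Proof of Theorem \ref{infinite}.}
(a) Let $\Lambda\subset\mathbb Z^d$ be finite and let $Q$ be a cube which
strictly contains it. Consider the ferromagnet on $Q\cup\{*\}$ with couplings
$\beta J_{xy}$ inside $Q$, and with
\[
K_{x*}=\beta\sum_{y\notin Q}J_{xy}\quad(x\in\Lambda),\qquad
K_{y*}=M\quad(y\in Q\setminus\Lambda).
\]
Theorem \ref{main} applies for every $M\ge0$. Condition on $\sigma_*=e_1$,
which does not affect rotation invariant quantities, and let $M\to\infty$. The
spins in $Q\setminus\Lambda$ converge in law to $e_1$. The spins in $\Lambda$
converge in law to the Gibbs distribution with boundary condition $e_1$.
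Taking $y\in Q\setminus\Lambda$ in Theorem \ref{main}, we see that this
distribution satisfies $\av{\sigma_x\cdot e_1}\ge1-CND(J)/\beta$ for all
$x\in\Lambda$. Any weak limit point as $\Lambda\uparrow\mathbb Z^d$ is a Gibbs
state with the same bound.

(b) By (\ref{reg}) the couplings are summable, and the non-increasing function
$J_*(n)=\min_{k\le n}J(k)$ satisfies $cJ\le J_*\le J$. If $D(J)<\infty$, part
(a) applies with $J_*$.

For the converse put $\mathcal E(\theta)=\sum_nJ(n)(1-\cos n\theta)$. The
Mermin--Wagner theorem, in the form given by Bonato, Perez and Klein
\cite{BPK}, excludes spontaneous magnetization at every positive temperature
if $\int_0^1d\theta/\mathcal E(\theta)=\infty$. For $0<\theta\le1/m$ condition
(\ref{reg}) gives
\[
\mathcal E(\theta)\le\frac1{m^2}\sum_{n\le m}n^2J(n)+2\sum_{n>m}J(n)
\le C'mJ(m).
\]
So the integral over $[1/(m+1),1/m]$ is at least $1/(2C'm^3J(m))$, and the
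whole integral diverges when $D(J)=\infty$. \hfill$\square$

\section{Appendix: Two auxiliary estimates}

The first lemma is a standard maximal inequality, see M\'oricz \cite{Moricz}.
We include the proof for the case that we need.

\begin{Lemma}\label{maximal}
Let $S_0=0,S_1,\dots,S_n$ be real random variables, let $u_1,\dots,u_n>0$ and
$u=\sum_lu_l$. If $\|S_j-S_i\|_4\le(u_{i+1}+\dots+u_j)^{1/2}$ for all $i<j$,
then $\|\max_j|S_j|\,\|_4\le7\sqrt u$.
\end{Lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $h$ be the least
index with $u_1+\dots+u_h>u/2$. Put $M_1=\max_{j<h}|S_j|$ and
$M_2=\max_{j\ge h}|S_j-S_h|$. By the induction hypothesis each of
$\mathbb EM_1^4$ and $\mathbb EM_2^4$ is at most $7^4u^2/4$. Since
$\max_j|S_j|\le|S_h|+(M_1^4+M_2^4)^{1/4}$, the norm in question is at most
$(1+7\cdot2^{-1/4})\sqrt u\le7\sqrt u$.
\end{proof}

Part (a) of the next lemma rests on the classical diamagnetic inequality:
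inserting phases into the bonds of a plane rotator does not increase its
partition function (cf.\ \cite{BFS}).

\begin{Lemma}\label{rotator}
Consider a plane rotator with angles $\varphi_v$. Let $v_0,\dots,v_n$ be
distinct sites with $\kappa_j=K_{v_{j-1}v_j}>0$, and let $r=\sum_j1/\kappa_j$.
Let $\Delta_j$ and $\Phi_j$ be the representatives in $(-\pi,\pi]$ of
$\varphi_{v_j}-\varphi_{v_{j-1}}$ and $\varphi_{v_j}-\varphi_{v_0}$,
respectively. Then

(a) $\av{\exp(\sum_jt_j\sin\Delta_j)}\le\exp(\sum_jt_j^2/(2\kappa_j))$ for all
real $t_1,\dots,t_n$;

(b) $\av{1-\cos\Delta_j}\le4/\kappa_j$;

(c) $\av{\max_j\Phi_j^2}\le500r$.
\end{Lemma}

\begin{proof}
For $\kappa\ge0$ the Fourier coefficients of $e^{\kappa\cos\theta}$ are
nonnegative and non-decreasing in $\kappa$, as the exponential series shows.
Expand the factor belonging to each bond in its Fourier series and integrate.
This writes the partition function $Z$ as a convergent sum of nonnegative
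terms. Consequently $Z$ is non-decreasing in each coupling. Replacing
$\cos\Delta_j$ by $\cos(\Delta_j-\alpha_j)$ multiplies the terms by complex
numbers of modulus one, so it does not increase $Z$.

(a) We have
$\kappa_j\cos\Delta_j+t_j\sin\Delta_j=\kappa_j'\cos(\Delta_j-\alpha_j)$ with
$\kappa'_j=(\kappa_j^2+t_j^2)^{1/2}$ and a suitable $\alpha_j$. Removing the
phases, we bound the expectation by
\[
\Big\langle\exp\sum_j(\kappa_j'-\kappa_j)\cos\Delta_j\Big\rangle
\le\exp\sum_j(\kappa_j'-\kappa_j)\le\exp\sum_j\frac{t_j^2}{2\kappa_j}.
\]

(b) Expanding (a) to second order at $t=0$ gives
$\av{\sin^2\Delta_j}\le1/\kappa_j$. The monotonicity of $Z$ gives
$\av{e^{-\kappa_j\cos\Delta_j}}\le1$, so the event $\cos\Delta_j\le-1/2$ has
probability at most $e^{-\kappa_j/2}\le1/\kappa_j$. Outside this event
$1-\cos\Delta_j\le2\sin^2\Delta_j$, and on it $1-\cos\Delta_j\le2$.

(c) Let $S_j=\sum_{l\le j}\sin\Delta_l$, and for $i<j$ let
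$w=\sum_{i<l\le j}1/\kappa_l$. By (a), the probability of $|S_j-S_i|>s$ is at
most $2e^{-s^2/(2w)}$. Hence $\av{|S_j-S_i|^4}\le16w^2$. Lemma \ref{maximal}
with $u_l=4/\kappa_l$ yields $\av{\max_jS_j^2}\le196r$.

Put $W=\sum_l|\Delta_l-\sin\Delta_l|$. For $|\theta|\le\pi$ we have
$|\theta-\sin\theta|\le|\theta|^3/6\le3(1-\cos\theta)$, so $\av W\le12r$ by
(b). Since $\Phi_j$ is congruent to $\Delta_1+\dots+\Delta_j$ modulo $2\pi$,
\[
|\Phi_j|\le|S_j|+\min(\pi,W),\qquad\text{whence}\qquad
\Phi_j^2\le2S_j^2+2\pi W .
\]
Thus $\av{\max_j\Phi_j^2}\le(392+24\pi)r\le500r$.
\end{proof}

\end{document}
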